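# Bounded reduced flows and global existence for cubic wave–Klein–Gordon systems, with counterexamples to the weak null conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For cubic wave–Klein–Gordon systems in two space dimensions, we show that small solutions are global and their wave part decays at the free rate if and only if the reduced ODE has uniformly bounded solutions. This replaces the KMS condition in a theorem of Cheng by a strictly weaker, necessary and sufficient one, and it removes the compact support assumption. We also show that the weak null condition does not imply global existence. This holds even for pure wave systems $\Box u=F(\partial u)$, in both two and three dimensions.

## 1. Introduction

Write $\tau=1+t$, $r=|x|$, $\omega=x/r$, $\partial_\pm=\partial_t\pm\partial_r$ and $\Box=\partial_t^2-\Delta$. On $[0,\infty)\times\mathbb R^2$ consider

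$$(\Box+m_j^2)u_j=F_j(U),\qquad (u,u_t)|_{t=0}=(f,g).\tag{1.1}$$

Here $u=(v,w)$, where $v$ collects the components with $m_j>0$ (possibly none) and $w$ those with $m_j=0$. We set $U=(v,\partial v,\partial w)$. The function $F$ is smooth and $F(U)=O(|U|^3)$.

Let $F^{\rm w}(\partial w)$ be the cubic Taylor part of $F(0,0,\partial w)$. A subscript $W$ denotes the rows belonging to $w$. With $\nu=(1,-\omega)$, the *reduced system* is

$$\frac{dY}{ds}=P(\omega,Y):=\tfrac12F^{\rm w}_W\big((\nu_aY)_a\big).\tag{1.2}$$

It models $Y=\frac12r^{1/2}\partial_-w$ along outgoing light rays, with $s=\log r$. In the notation of [2], $P=-\frac12F_W^{\rm red}$. In three dimensions one uses the quadratic part of $F$ instead.

### Previous results

Cheng [2] proved global existence for (1.1) with data $\varepsilon(f,g)$, where $f,g\in C_c^\infty$ are fixed and $\varepsilon$ is small. He assumed the condition of Katayama, Matsumura and Sunagawa [9]:

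**(KMS)** There is a continuous symmetric positive definite matrix $J(\omega)$ with $Y^TJ(\omega)P(\omega,Y)\le0$ for all $\omega,Y$.

To my knowledge this is the weakest known sufficient condition that allows arbitrary couplings with $v$. The related results are the following.

- For pure wave systems, Alinhac [1] and Keir [10] in three dimensions, and Katayama [7] in two, treat triangular reduced systems whose solutions may grow.
- For pure wave systems in three dimensions, Keir [11] assumes that reduced solutions are bounded and also stable under exponentially decaying forcing.
- Dong, Ma and Yuan [3] treat noncompactly supported data for two-dimensional wave–Klein–Gordon systems with quadratic null forms.

The *weak null condition* of Lindblad and Rodnianski [14] asks only that reduced solutions be global and grow at most exponentially in $s$. Kadar [6] showed that it does not imply global existence when undifferentiated wave components appear in $F$. For derivative nonlinearities, its sufficiency is the *weak null conjecture* of [10, Conjecture 5.3.2]; see also [6, §1.2] and [8, §1]. I know of no earlier resolution of that case.

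### New results

We use the following condition.

**(B)** There is $C_0$ such that, for every $\omega$, every solution of (1.2) satisfies $|Y(s)|\le C_0|Y(0)|$ for $s\ge0$.

By homogeneity, (B) says only that the solutions starting in the unit ball stay in a common bounded set.

**Theorem 1.** *For the system (1.1), the following are equivalent.*

*(a) Condition (B) holds.*

*(b) There are $\varepsilon_0,C>0$ such that all smooth data with*
$$\varepsilon:=\|\langle x\rangle^5f\|_{H^6}+\|\langle x\rangle^5g\|_{H^5}\le\varepsilon_0$$
*give a global smooth solution with $|\partial w|\le C\varepsilon\tau^{-1/2}$.*

*In this case $|v|+|\partial v|\le C\varepsilon\tau^{-2/3}$, and $v$ is asymptotically free in $H^1\times L^2$. On each outgoing ray, $\frac12r^{1/2}\partial_-w=Z(\log r)+O(r^{-1/8})$ for an exact solution $Z$ of (1.2).*

Under (KMS) the form $Y^TJY$ is nonincreasing, so (KMS) implies (B). The converse fails. Take
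$$F_W^{\rm w}=\big((\partial_tw_2)^3,\,-(\partial_tw_1)^3\big).$$
The nonzero reduced orbits are periodic and fill the curves $Y_1^4+Y_2^4=c$, so (B) holds. A nonincreasing positive definite quadratic form would be constant on these curves, which are not ellipses. Hence (KMS) fails. Global existence for this wave system was predicted heuristically in [6, §1.3]. Theorem 1 proves it, with arbitrary cubic Klein–Gordon couplings.

Condition (B) is necessary for the decay in (b), but not for global existence alone, as $\Box a=0$, $\Box b=2a_t^3$ shows. So it is natural to ask whether the weak null condition suffices for global existence.

We use a strong form of that condition. Let the reduced field have degree $p$ and be independent of $\omega$. We say that **(WN)** holds if its flow $\Phi_s$ is defined for all $s\ge0$ and
$$|\nabla^l_{s,\xi}\Phi_s(\xi)|\le C_le^{C_ls}\qquad(|\xi|\le1,\ s\ge0,\ l\ge0).$$
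We have $\Phi_s(\varepsilon\xi)=\varepsilon\Phi_{\varepsilon^{p-1}s}(\xi)$. So under (WN), reduced solutions with data of size $\varepsilon$ grow at most like $\varepsilon r^{C\varepsilon^{p-1}}$, and so do all their derivatives.

**Theorem 2.** *For each of the following systems there is a radial $g\in C_c^\infty$ such that the solution with data $(0,\varepsilon g)$ blows up in finite time for every sufficiently small $\varepsilon>0$.*

*(i) The polynomial system (5.2) of eleven real wave equations $\Box u=F(\partial u)$ on $\mathbb R^{1+n}$, for $n=2$ and for $n=3$. Its leading part is cubic if $n=2$ and quadratic if $n=3$, and it satisfies (WN).*

*(ii) The following system of the form (1.1), whose reduced system is $b'=a^3$, $a'=d'=y'=0$:*
$$\Box a=\Box d=0,\quad \Box b=2a_t^3,\quad(\Box+1)z=2b_t^2z_t+|\partial d|^4,\quad\Box y=y_t^4+|\partial z|^4.$$

Part (i) disproves the weak null conjecture. Part (ii) shows that, with arbitrary Klein–Gordon couplings, (B) cannot be relaxed even to linear growth in $s$.

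## 2. Tools

Let $\Gamma$ range over $\partial_t,\partial_1,\partial_2$, $\Omega=x_1\partial_2-x_2\partial_1$ and $L_i=x_i\partial_t+t\partial_i$. These fields commute with $\Box+m^2$. Put
$$|\phi|_l=\sum_{|\alpha|\le l}|\Gamma^\alpha\phi|,\qquad E_l(t)=\big\||U(t)|_l\big\|_{L^2},\qquad\bar\partial=(\partial_+,r^{-1}\Omega).$$
Then $|\partial\phi|_l$ is comparable to $\sum_{|\alpha|\le l}|\partial\Gamma^\alpha\phi|$, and $\partial_a\phi=\frac12\nu_a\partial_-\phi+O(|\bar\partial\phi|)$.

If $|U|_2\le1$ and $l\le5$, the chain rule gives
$$|F(U)|_l\le C\big(|U|^2|U|_l+|U|^2_{\min(2,l-1)}|U|_{l-1}\big),\tag{2.1}$$
with the last term absent for $l=0$. We also use Klainerman's inequality [12] for spatially compactly supported functions:
$$\langle r\rangle^{1/2}|\phi|\le C\big\||\phi|_2\big\|_{L^2}.\tag{2.2}$$

The next estimate is of Klainerman–Sideris type [13].

**Lemma 3.** $\ \langle t-r\rangle|\partial^2\psi|+(\tau+r)|\bar\partial\partial\psi|\le C\big(|\partial\psi|_1+(\tau+r)|\Box\psi|\big)$.

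*Proof.* Let $S=t\partial_t+r\partial_r$. Direct calculation gives
$$S\psi_t=\sum_iL_i\partial_i\psi+t\Box\psi,\qquad S\partial_i\psi=L_i\psi_t+\sum_j(x_j\partial_i-x_i\partial_j)\partial_j\psi-x_i\Box\psi.$$
Now apply to $\partial\psi$ the identities $(t\pm r)\partial_\pm=S\pm\omega\cdot L$ and $(t+r)r^{-1}\Omega=\Omega+\omega_1L_2-\omega_2L_1$. ∎

The following argument uses an operator familiar from the work of Hayashi and Naumkin [4].

**Lemma 4.** *Let $m>0$, let $\phi$ be real, smooth and spatially compactly supported, and put $G=(\Box+m^2)\phi$. At each time,*
$$\|\phi\|_{L^\infty}\le C\tau^{-3/4}\Big(\big\||\phi|_3\big\|_{L^2}+\big\|\langle x\rangle|G|_1\big\|_{L^2}\Big).$$

*Proof.* Put $D=(m^2-\Delta)^{1/2}$, $z=D\phi+i\phi_t$ and $h=e^{itD}z$. Since $Dx_jD=x_jD^2-\partial_j$,
$$e^{-itD}x_jh=(x_j+itD^{-1}\partial_j)z=iL_j\phi+D^{-1}(x_jG-L_j\phi_t-\partial_j\phi).$$
So $\|h\|_{H^2}+\|xh\|_{H^2}$ is bounded by a constant times the bracket in the statement. The same is then true of $\|h\|_{W^{2,8/7}}$, because $\langle x\rangle^{-1}\in L^{8/3}(\mathbb R^2)$.

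The standard Klein–Gordon dispersive estimate [15] gives
$$\|z\|_{L^8}=\|e^{-itD}h\|_{L^8}\le C\tau^{-3/4}\|h\|_{W^{2,8/7}}.$$
Finally, $\|\phi\|_{L^\infty}\le C\|D\phi\|_{L^8}\le C\|z\|_{L^8}$. ∎

The next lemma replaces the Lyapunov function in (KMS). It also shows that the stability hypothesis of [11] follows from uniform boundedness.

**Lemma 5.** *Let $P(\omega,\cdot)$ be a homogeneous polynomial field of degree $p\ge2$, with bounded coefficients, satisfying (B). Let $\lambda>0$ and $C_1=C_0(1+2/\lambda)$. Suppose $\eta$ is small and*
$$|Y(0)|\le\eta,\qquad|Y'-P(\omega,Y)|\le\eta e^{-\lambda s}\quad\text{on }[0,s_*).$$
*Then $|Y|\le C_1\eta$ on $[0,s_*)$. If $s_*=\infty$, some exact solution $Z$ satisfies $|Y-Z|\le2\lambda^{-1}\eta e^{-\lambda s}$.*

*Proof.* Take $\eta$ so small that $P(\omega,\cdot)$ has Lipschitz constant at most $\lambda/2$ on the ball of radius $4C_1\eta$. By continuity, it suffices to show that $|Y|\le2C_1\eta$ on $[0,s_1]$ implies $|Y(s_1)|\le C_1\eta$.

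Solve the exact equation *backwards* from $Z(s_1)=Y(s_1)$. While $Z$ stays in the ball, Gronwall's inequality gives
$$|Z(s)-Y(s)|\le\int_s^{s_1}e^{\lambda(\sigma-s)/2}\eta e^{-\lambda\sigma}\,d\sigma\le2\lambda^{-1}\eta e^{-\lambda s}.$$
Hence $|Z|\le3C_1\eta$, so $Z$ extends to $s=0$, and $|Z(0)|\le(1+2/\lambda)\eta$. By (B), $|Y(s_1)|=|Z(s_1)|\le C_1\eta$.

For the last claim, let $s_1\to\infty$ along a sequence for which $Z(0)$ converges. ∎

**Lemma 6.** *Let $n\in\{2,3\}$ and $k=(n-1)/2$. There are $R\in(1,2)$ and a radial $g_1\in C_c^\infty(\mathbb R^n)$, supported in $|x|\le2$, such that the free wave $\varphi$ with data $(0,g_1)$ satisfies*
$$\tfrac12r^k\partial_-\varphi\to1\quad\text{and}\quad\tfrac12\partial_-(r^k\varphi)\to1\qquad\text{as }t\to\infty\text{ along }r=t+R.$$

*Proof.* Take $g_1>0$ on $|x|<2$. By [5, §6.2], along $r=t+\rho$ we have
$$r^k(\varphi,\varphi_t,\varphi_r)\to(\mathcal F,-\mathcal F',\mathcal F')(\rho),$$
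where $\mathcal F$ is the Friedlander radiation field. It is a positive multiple of $\int_{x_1>\rho}(x_1-\rho)^{-1/2}g_1\,dx$ if $n=2$, and of $\int_{x_1=\rho}g_1\,dS$ if $n=3$. Thus $\mathcal F(1)>0=\mathcal F(2)$. Choose $R$ with $\mathcal F'(R)<0$ and multiply $g_1$ by a suitable constant. ∎

## 3. Proof of Theorem 1

Assume (B), and first let the data be compactly supported. The local smooth solution continues as long as $U$ stays bounded. Expressing time derivatives through the equation gives $E_5(0)+\sup_x|U(0,x)|_2\le C\varepsilon$.

Fix $\delta=1/100$ and $\kappa=\delta/11$, and put $\eta=M\varepsilon$ with $M\geq1$ to be chosen. Suppose that on $[0,T]$
$$E_5(t)\le\eta\tau^\delta,\qquad|U|_2\le\tau^{\delta-1/2}.\tag{3.1}$$
We improve both bounds for small $\eta$. Constants are independent of $M$, $T$ and the support of the data. The use of profile equations in Steps 2 and 3 follows [8, 9, 2].

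### Step 1: rough decay

By (2.2) and (3.1), $(\tau+r)|U|_2^2\le C\tau^{2\delta}$. Hence
$$(\tau+r)|F|_l\le C\tau^{2\delta}|U|_l\qquad(l\le5).\tag{3.2}$$
Put $q=r-\tau$. Lemma 3 gives, for $|\alpha|\le4$,
$$\langle q\rangle|\partial^2\Gamma^\alpha w|+(\tau+r)|\bar\partial\partial\Gamma^\alpha w|\le C\tau^{2\delta}|U|_{|\alpha|+1}.\tag{3.3}$$
We claim that
$$|(v,\partial v)|_2\le C\eta\tau^{3\delta-3/4},\tag{3.4}$$
$$|\partial w|_2\le C\eta\tau^{3\delta-1/2}\langle q\rangle^{-1/4},\tag{3.5}$$
$$|\bar\partial\Gamma^\alpha w|\le C\eta\tau^{3\delta}r^{-1}\qquad(|\alpha|\le3).\tag{3.6}$$

For (3.4), apply Lemma 4 to the components of $\Gamma^\alpha(v,\partial v)$ with $|\alpha|\le2$, and use (3.2).

For (3.5), let $\phi=\partial\Gamma^\alpha w$ with $|\alpha|\le2$. Radial integration, Sobolev's inequality on the circle and (3.3) give
$$r\langle q\rangle|\phi|^2\le C\sum_{j=0}^1\int\big(|\Omega^j\phi|^2+\langle q\rangle|\Omega^j\phi||\partial_r\Omega^j\phi|\big)dx\le C\eta^2\tau^{4\delta}.$$
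This settles the region $r\ge\tau/4$. For $r\le\tau/4$, put $h=\chi(x/\tau)\phi$, where $\chi=1$ on $|x|\le\frac14$ and $\chi$ is supported in $|x|\le\frac12$. On the support of $h$ we have $\langle q\rangle\approx\tau$, so (3.3) gives $\|\nabla h\|_{H^1}\le C\eta\tau^{3\delta-1}$. By Gagliardo–Nirenberg,
$$\|h\|_{L^\infty}\le C\|h\|_{L^4}^{1/2}\|\nabla h\|_{L^4}^{1/2}\le C\|h\|_{L^2}^{1/4}\|\nabla h\|_{H^1}^{3/4}\le C\eta\tau^{3\delta-3/4}.$$

For (3.6), note that $\partial_r\bar\partial\psi=\sum_j\omega_j\bar\partial\partial_j\psi$. Integrating (3.3) from spatial infinity, and using Cauchy–Schwarz and Sobolev's inequality on the circle,
$$|\bar\partial\Gamma^\alpha w|\le C\tau^{2\delta}\int_r^\infty|U(t,\rho\omega)|_4\frac{d\rho}\rho\le\frac{C\tau^{2\delta}}r\Big(\int_0^\infty|U(t,\rho\omega)|_4^2\,\rho\,d\rho\Big)^{1/2}\le\frac{C\tau^{2\delta}E_5}r.$$

### Step 2: sharp decay

Outside the wave zone $\mathcal Z=\{|q|\le\tau/2\}$, (3.4) and (3.5) already give $|U|_2\le C\eta\tau^{-1/2}$.

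A ray with fixed $(q,\omega)$ enters $\mathcal Z$ at $\tau_0=\max(1,2|q|)$, at a radius $r_0\ge\frac12$, and then stays in $\mathcal Z$. Parametrize it by $s=\log(r/r_0)$. Then $d/ds=r\partial_+$ and $e^s\le3\tau$.

For $|\alpha|\le2$ put $Y^\alpha=\frac12r^{1/2}\partial_-\Gamma^\alpha w$. By (3.5), $|Y^\alpha|\le C\eta$ at $s=0$. Writing $\Box$ in polar coordinates,
$$\frac{dY^\alpha}{ds}=\tfrac12r^{3/2}\Gamma^\alpha F_W+\tfrac14r^{1/2}\partial_+\Gamma^\alpha w+\tfrac12r^{-1/2}\Omega^2\Gamma^\alpha w.\tag{3.7}$$
By (3.6), the last two terms are $O(\eta\tau^{3\delta-1/2})$, and
$$r^{1/2}\partial_a\Gamma^\alpha w=\nu_aY^\alpha+O(\eta\tau^{3\delta-1/2}).$$
Moreover,
$$|F-F^{\rm w}|\le C\big(|U|^2|(v,\partial v)|+|U|^4\big)\le C\eta\tau^{9\delta-7/4}.$$
Therefore $Y=Y^0$ satisfies
$$|Y'-P(\omega,Y)|\le C\eta\tau^{9\delta-1/4}\le C\eta e^{-s/8}.\tag{3.8}$$
Lemma 5 gives $|Y|\le C\eta$. **This is the only use of (B) in the bootstrap.** It follows that
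$$|U|\le C\eta\tau^{-1/2}\quad\text{everywhere.}\tag{3.9}$$

### Step 3: two vector fields

Let $y_l=\sum_{|\alpha|\le l}|Y^\alpha|$. In $\mathcal Z$ we have $r^{1/2}|U|_l\le C(y_l+\eta)$ for $l\le2$. By (2.1), (3.7) and (3.9),
$$y_l(s)\le C\eta+C\int_0^s\big(\eta^2y_l+y_{l-1}^3+\eta\big)\,d\sigma\qquad(l=1,2).$$
For small $\eta$, Gronwall's inequality gives $y_1\le C\eta e^{\kappa s/4}$ and then $y_2\le C\eta e^{\kappa s}$. Thus
$$|U|_2\le C\eta\tau^{\kappa-1/2}\quad\text{everywhere.}\tag{3.10}$$
This improves the second bound in (3.1).

### Step 4: energy

The energy inequality, (2.1), (3.9) and (3.10) give, with $E_{-1}=0$,
$$E_l(t)\le C\varepsilon+C\eta^2\int_0^t\big((1+t')^{-1}E_l+(1+t')^{2\kappa-1}E_{l-1}\big)\,dt'\qquad(l\le5).$$
Put $N_l=\sup_{[0,T]}\tau^{-(2l+1)\kappa}E_l$. If $C\eta^2\le\kappa/2$, then $N_l\le C\varepsilon+\frac12N_l+\frac12N_{l-1}$. Hence $E_5\le C_2\varepsilon\tau^\delta$, with $C_2\geq1$ independent of $M$.

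Take $M=2C_2$ and then $\varepsilon_0$ small. This closes the bootstrap, so the solution is global.

For general data, multiply $(f,g)$ by $\chi(x/j)$. The truncated data have norm at most $C\varepsilon$. By finite propagation speed, the corresponding solutions agree on any given compact set once $j$ is large. They define a global smooth solution obeying all the estimates above. This proves (b).

### Step 5: the additional conclusions

The decay of $v$ follows from (3.4). The asymptotics along rays follow from (3.8) and Lemma 5.

For scattering we use the Kosecki–Tsutsumi transformation $\tilde v_j=v_j-m_j^{-2}F_j^{\rm w}(\partial w)$, as in [2]. It satisfies
$$(\Box+m_j^2)\tilde v_j=F_j-F_j^{\rm w}-m_j^{-2}\Box F_j^{\rm w}.$$
Here $\|F-F^{\rm w}\|_{L^2}\le C\tau^{\delta-7/6}$. By (3.2) and (3.3),
$$|\Box F^{\rm w}|\le C\big(|\partial w|^2|F|_1+|\partial w||\partial^2w||\bar\partial\partial w|\big)\le C\tau^{2\delta-1}|U|_1^3.$$
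So the source lies in $L^1_tL^2_x$, and $\tilde v$ is asymptotically free. The energy norm of $v-\tilde v$ is $O(\tau^{\delta-1})$, so $v$ is asymptotically free too.

### Step 6: (b) implies (a)

Assume (b). It gives $|Y|\le C\varepsilon\le C\eta$ in $\mathcal Z$ directly. So the bootstrap closes without (B), and (3.8) holds for all time.

Fix $\omega$ and a unit vector $\xi$. Take $g_1,R,\varphi$ from Lemma 6, and choose the data $w_t(0)=\lambda\xi g_1$, with all other data zero. Let $Y_\lambda(s)$ be the profile on the ray $x=(t+R)\omega$. By (b), $|Y_\lambda|\le C_*\lambda$, with $C_*$ independent of $\omega$, $\xi$ and small $\lambda>0$.

On bounded time intervals, $w=\lambda\xi\varphi+O(\lambda^3)$ in $C^1$. Hence
$$\lim_{s_1\to\infty}\lim_{\lambda\to0}\lambda^{-1}Y_\lambda(s_1)=\xi.$$
By (3.8), the function $X(\sigma)=\lambda^{-1}Y_\lambda(s_1+\lambda^{-2}\sigma)$ satisfies
$$X(\sigma)=X(0)+\int_0^\sigma P(\omega,X)\,d\sigma'+O(e^{-s_1/8}),\qquad|X|\le C_*,$$
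uniformly in $\lambda$ and $\sigma\ge0$.

Let $Z$ solve (1.2) with $Z(0)=\xi$. Send $\lambda\to0$ and then $s_1\to\infty$. By Gronwall's inequality, $X\to Z$ on every compact forward interval of existence of $Z$. Therefore $|Z|\le C_*$, and (B) follows by scaling. ∎

## 4. A blow-up criterion

From now on $n\in\{2,3\}$, $k=(n-1)/2$ and $p=1+1/k$. Thus $p=3$ if $n=2$, and $p=2$ if $n=3$. We fix $R$ and $g_1$ as in Lemma 6.

For a radial solution of $(\Box+m^2)\psi=H$, put $\Psi=r^k\psi$, $V=\frac12\partial_-\Psi$ and $W=\frac12\partial_+\Psi$. Then
$$\partial_+V=\partial_-W=\tfrac12r^kH+\tfrac12\big(k(1-k)r^{-2}-m^2\big)\Psi,\qquad\Psi_t=V+W,\qquad\Psi_r=W-V.\tag{4.1}$$

Fix a smooth radial $g_0\ge0$ which vanishes for $r\ge R$ and equals $\exp(-\log^2(R-r))$ for $R-\frac12\le r<R$. This is possible because that expression vanishes to infinite order at $r=R$.

**Proposition 7.** *Let $m\ge0$ and $\varepsilon>0$. Let $\mu$ be a smooth real radial function with $|\mu|+|\nabla\mu|\le C\tau^K$ for some $K\ge0$. Suppose that*
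$$\Box d=0,\qquad(\Box+m^2)z=2\mu z_t+|\partial d|^4,\qquad\Box y=y_t^4+|\partial z|^4\tag{4.2}$$
*has a global smooth solution with $d_t(0)=\varepsilon g_0$ and all other data zero. Put $\Lambda(t)=\int_0^t\mu(t',r=t'+R)\,dt'$. Then, for all large $T$,*
$$\Lambda(T)-\Lambda(t_1)\le C\log^2T\qquad(0\le t_1\le T-1).$$

*Proof.* The functions $d,z,y$ are radial and vanish for $r\ge t+R$. Constants in this proof may depend on $\varepsilon$.

*An upper bound for $z$.* Let $I(t)=\int y_t\,dx$. By Hölder's inequality,
$$I'=\int\big(y_t^4+|\partial z|^4\big)\,dx\ge c\tau^{-3n}I^4.$$
If $I(t)>0$, integrating $I'/I^4$ over $[t,\infty)$ gives $I(t)\le C\tau^n$. Since $I(t)\ge\int_0^t\!\int|\partial z|^4$, Hölder's inequality yields
$$\int_0^t\!\int|\partial z|\,dx\,dt'\le C\tau^{n+1}.\tag{4.3}$$

*A lower bound in a thin layer.* Put
$$A=T^{K+2},\qquad h=A^{-4},\qquad J_t=[t+R-h,\,t+R].$$
For large $T$ we have $h<\min(\frac12,R-1)$. Also, $A$ exceeds $42$, $T+1$, $m^2+1$ and $\sup_{t\le T+1}(|\mu|+|\nabla\mu|)$.

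Fix $T'\le T+1$, and let $\|\cdot\|$ be the $L^1(dr\,dt)$ norm on the layer $\{0\le t\le T',\ r\in J_t\}$.

We treat two cases at once. Either $\psi=z$ and $N=\frac12r^k|\partial d|^4$, or $\psi=d$ and $\mu,\Lambda,m,N$ are replaced by zero. In both cases $N\ge0$, and $V=W\ge0$ at $t=0$. Let a tilde denote multiplication by $e^{-\Lambda(t)}$. Since $|\mu-\Lambda'|\le Ah$ in the layer, (4.1) gives
$$\partial_+\tilde V=\tilde N+\mathcal E,\qquad|\mathcal E|\le A\big(h|\tilde V|+|\tilde W|+|\tilde\Psi|\big),$$
$$\partial_-\tilde W=\tilde N+\mathcal E',\qquad|\mathcal E'|\le A\big(|\tilde V|+|\tilde W|+|\tilde\Psi|\big).$$

Set $Q=\int_{J_0}V(0,r)\,dr+\|\tilde N\|$. Integrating in $r$, along outgoing rays, and along incoming rays gives respectively
$$\|\tilde\Psi\|\le h\big(\|\tilde V\|+\|\tilde W\|\big),\qquad\|\tilde V\|\le A\big(Q+\|\mathcal E\|\big),\qquad\|\tilde W\|\le h\big(Q+\|\mathcal E'\|\big).$$
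For the last bound, an incoming ray spends time at most $h/2$ in the layer. It enters either at $t=0$ or through the front $r=t+R$, where $W=0$.

Since $\|\mathcal E'\|\le2A(\|\tilde V\|+\|\tilde W\|)$ and $Ah\le\frac14$, we get $\|\tilde W\|\le2hQ+4Ah\|\tilde V\|$. Consequently
$$\|\mathcal E\|\le2A\big(h\|\tilde V\|+\|\tilde W\|\big)\le14A^3h\big(Q+\|\mathcal E\|\big)\le\tfrac13\big(Q+\|\mathcal E\|\big).$$
Thus $\|\mathcal E\|\le Q/2$. Integrating the equation for $\tilde V$ over the layer gives
$$\int_{J_{T'}}V(T',r)\,dr\ge\tfrac12e^{\Lambda(T')}Q.\tag{4.4}$$
Because $\psi$ vanishes on the front, we also have
$$\int_{J_t}|V|\,dr\le C\int_{J_t}r^k|\partial\psi|\,dr.\tag{4.5}$$

*Conclusion.* For $\psi=d$,
$$Q\ge\tfrac14\varepsilon h\exp\big(-\log^2(h/2)\big)\ge e^{-C\log^2T}.$$
So (4.4), (4.5) and Hölder's inequality give
$$\int_{J_t}r^k|\partial d|^4\,dr\ge e^{-C\log^2T}\qquad(0\le t\le T+1).$$

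Now take $\psi=z$ and $T'\in[T,T+1/A]$. In $Q$, keep only the times $t\in[t_1,t_1+1/A]$. Since $|\Lambda'|\le A$,
$$\int_{J_{T'}}r^k|\partial z(T',r)|\,dr\ge\exp\big(\Lambda(T)-\Lambda(t_1)-C\log^2T\big).$$
Integrating in $T'$ and comparing with (4.3) proves the proposition. ∎

The coefficient $\mu$ will be generated by a triangular wave system. Let $X=(X_0,\dots,X_L)$, with $X_0$ real and the other entries real or complex. Let $P_*$ be a field that is polynomial and homogeneous of degree $p$ in the real and imaginary parts of $X$, of the form
$$P_{*,0}=0,\qquad P_{*,j}=\lambda_jX_0^{p-1}X_j+Q_j(X_0,\dots,X_{j-1})\quad(j\geq1).$$
Fix a vector $\mathbf e$ with $\mathbf e_0=1$, and consider
$$\Box\phi=2P_*(\phi_t),\qquad(\phi,\phi_t)|_{t=0}=(0,\varepsilon g_1\mathbf e).\tag{4.6}$$
These are linear equations solved one after another. So $\phi$ is global, smooth, radial, and supported in $r\le t+2$.

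**Lemma 8.** *Let $\mathfrak m$ be a real homogeneous polynomial of degree $p-1$, and let $\varepsilon$ be small. Then $\mu=\mathfrak m(\phi_t)$ and $\nabla\mu$ are bounded by a power of $\tau$. Along $r=t+R$, with $s=\log r$, the vector $V=\frac12\partial_-(r^k\phi)$ satisfies*
$$V=O(\varepsilon e^{s/10}),\qquad \frac{dV}{ds}=P_*(V)+O(\varepsilon e^{-s/2}),\qquad V_0=\varepsilon+O(\varepsilon e^{-s/2}),$$
*and $r\mu=\mathfrak m(V)+O(e^{-s/2})$. The implied constants are independent of $\varepsilon$.*

*Proof.* Since $\phi_0$ is a free wave, $(\partial_t\phi_0)^{p-1}$ and its derivatives are $O(\tau^{-1})$. The energy inequality in the algebra $H^3$ shows, by induction on $j$, that $\|\partial\phi_j\|_{H^3}$ grows at most polynomially. This proves the first claim.

Since $k(p-1)=1$, equation (4.1) becomes
$$\partial_+V=\partial_-W=r^{-1}P_*(V+W)+\tfrac12k(1-k)r^{-2}\Psi.\tag{4.7}$$
Let $M_j(t)$ be the supremum of $|V_j|+|W_j|$ over the strip $1\le r-t'\le2$, $0\le t'\le t$. In the strip, $|\Psi_j|\le M_j$. Integration along characteristics and Gronwall's inequality give $M_0\le C\varepsilon$. For $j\ge1$ we then get
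$$M_j(t)\le C\varepsilon+C\int_0^t\Big(\frac{M_j}{(1+t')^2}+\frac{\varepsilon M_j+\sum_{i<j}M_i^p}{1+t'}\Big)dt'.$$
By induction on $j$, for each fixed $\gamma>0$ we have $M_j\le C\varepsilon\tau^\gamma$ once $\varepsilon$ is small.

Take $\gamma=1/10$. The right side of (4.7) is then $O(\varepsilon\tau^{-7/10})$. Incoming rays cross the strip in time at most $\frac12$, so $W=O(\varepsilon\tau^{-7/10})$. This gives the equation for $dV/ds$, and also the formula for $r\mu=\mathfrak m(V+W)$. Finally, $V_0\to\varepsilon$ by Lemma 6, and $dV_0/ds=O(\varepsilon e^{-s/2})$. ∎

On the ray we have $dt=r\,ds$. Proposition 7 and Lemma 8 therefore give the following.

**Corollary 9.** *Let $\varepsilon$ be small. If the coupled system (4.6), (4.2) with $\mu=\mathfrak m(\phi_t)$ and the stated data has a global smooth solution, then*
$$\int_{s_1}^{s_2}\mathfrak m(V(s))\,ds\le C_\varepsilon s_2^2$$
*for all large $s_2$ and all $s_1\in[\log R,\,s_2-1]$.*

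## 5. Proof of Theorem 2

### Part (ii)

Take $n=2$, $m=1$, $\phi=(a,b)$, $P_*=(0,X_0^3)$, $\mathfrak m=X_1^2$ and $\mathbf e=(1,0)$. Lemma 8 gives $V_1=\varepsilon^3s+O(1)$. Hence
$$\int_{\log R}^{s_2}\mathfrak m(V)\,ds=\tfrac13\varepsilon^6s_2^3+O(s_2^2).$$
By Corollary 9, the solution is not global. ∎

### Part (i)

We arrange that $\int_0^s\mathfrak m\le Cs$ along every reduced orbit starting in the unit ball, while $\int_{s_1}^{s_2}\mathfrak m$ is exponentially large on certain intervals. In the reduced system, strong amplification then only undoes earlier damping. In the PDE, the source $|\partial d|^4$ replenishes $z$ between the two phases.

Let $X_0,X_2\in\mathbb R$ and $X_1,X_3,X_4\in\mathbb C$. Define
$$\begin{aligned}P_*(X)&=X_0^{p-2}\Big(0,\ (\tfrac12+6i)X_0X_1,\ |X_1|^2,\ iX_0X_3+(1-i)|X_1|^2,\ 12iX_0X_4+X_1^2\Big),\\ \mathfrak m(X)&=-X_0^{p-2}\big(X_2-2\operatorname{Im}X_3+2\operatorname{Re}X_4\big).\end{aligned}\tag{5.1}$$
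The system is
$$\Box\phi=2P_*(\phi_t),\qquad\Box d=0,\qquad\Box z=2\mathfrak m(\phi_t)z_t+|\partial d|^4,\qquad\Box y=y_t^4+|\partial z|^4.\tag{5.2}$$
It has $8+3$ real components. Its reduced system is
$$X'=P_*(X),\qquad Z'=\mathfrak m(X)Z,$$
together with two constant components corresponding to $d$ and $y$.

**The system satisfies (WN).** First let $p=2$, and allow $s$ to have either sign. Write $X(0)=\xi$, $a=\xi_0$ and $\theta=as$. Then $X_0=a$ and
$$X_1=\xi_1e^{(1/2+6i)\theta},\qquad X_2=\xi_2+|\xi_1|^2\frac{e^\theta-1}a,$$
$$X_3=\xi_3e^{i\theta}+|\xi_1|^2\frac{e^\theta-e^{i\theta}}a,\qquad X_4=e^{12i\theta}\Big(\xi_4+\xi_1^2\frac{e^\theta-1}a\Big).$$
The quotients are smooth at $a=0$, since $(e^{\lambda as}-1)/a=\lambda\int_0^se^{\lambda a\sigma}d\sigma$. Thus $X$ and each of its derivatives in $(s,\xi)$ are $O(e^{C|s|})$ for $|\xi|\le1$.

Next, $Z(s)=Z(0)\exp\int_0^s\mathfrak m(X)\,d\sigma$. Each derivative of $Z$ is this exponential times a polynomial in $Z(0)$ and derivatives of the exponent. It therefore suffices to prove
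$$\int_0^s\mathfrak m(X)\,d\sigma\le C|s|\qquad(|\xi|\le1,\ s\in\mathbb R).\tag{5.3}$$
By continuity we may assume $a\ne0$. The terms containing $\xi_2,\xi_3,\xi_4$ contribute $O(|s|)$. The remaining terms contribute
$$-a^{-2}\Big[|\xi_1|^2\big(\beta(\theta)+2-2\cos\theta\big)+2\operatorname{Re}\big(\xi_1^2G(\theta)\big)\Big],$$
where
$$\beta(\theta)=e^\theta-1-\theta,\qquad G(\theta)=\int_0^\theta e^{12i\sigma}(e^\sigma-1)\,d\sigma.$$
Clearly $|G|\le\beta$, and integration by parts gives $|G|\le\frac16|e^\theta-1|$. There are two cases.

- If $|\theta|\le1$, then $\beta\le\frac34\theta^2\le2-2\cos\theta$. So $2|G|\le\beta+2-2\cos\theta$.
- If $|\theta|\ge1$, then $|e^\theta-1|\le3\beta$. So $2|G|\le\beta$.

In both cases the bracket is nonnegative. This proves (5.3), and hence (WN) for $p=2$.

For $p=3$, the whole reduced field is the previous one multiplied by the conserved quantity $X_0=a$. Its flow at time $s$ is the previous flow at time $as$. So (WN) holds in this case too.

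**The solution blows up.** Take $\mathbf e=(1,1,0,0,0)$ and the data of (4.6) and Proposition 7. Put $\theta=\varepsilon^{p-1}s$. By Lemma 8, we may replace $V_0$ by $\varepsilon$ in the equation for $dV/ds$, with a total error $O(\varepsilon e^{-s/4})$. In particular,
$$e^{-(1/2+6i)\theta}V_1(s)=c_\varepsilon+O(\varepsilon e^{-s/4})$$
for some $c_\varepsilon\in\mathbb C$, uniformly in $\varepsilon$.

The functions $\phi_1$ and $\phi_0$ have the same data. So for fixed $s$, $V_1(s)-V_0(s)=O(\varepsilon^2)$ as $\varepsilon\to0$. Letting $\varepsilon\to0$ and then $s\to\infty$ shows that $c_\varepsilon/\varepsilon\to1$. Hence $c_\varepsilon\ne0$ for all small $\varepsilon$.

Fix such an $\varepsilon$ and write $c=c_\varepsilon$. Constants may now depend on $\varepsilon$. The equations for $V_2,V_3,V_4$ have homogeneous solutions of constant modulus and integrable error terms. Integrating them gives
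$$V_2=\varepsilon^{-1}|c|^2e^\theta+O(1),\qquad V_3=\varepsilon^{-1}|c|^2e^\theta+O(1),\qquad V_4=\varepsilon^{-1}c^2e^{(1+12i)\theta}+O(1).$$
Therefore
$$\mathfrak m(V)=-\varepsilon^{p-3}|c|^2e^\theta\big(1+2\cos(12\theta+2\arg c)\big)+O(1).$$

Consider the intervals $[s_1,s_2]$ on which $12\theta+2\arg c$ lies within $\pi/6$ of an odd multiple of $\pi$. They recur periodically and have length $\pi/(36\varepsilon^{p-1})\ge1$. On them, $1+2\cos(12\theta+2\arg c)\le1-\sqrt3$. So along a sequence of intervals with $s_2\to\infty$,
$$\int_{s_1}^{s_2}\mathfrak m(V)\,ds\ge c'\exp(\varepsilon^{p-1}s_2)$$
for some $c'>0$. By Corollary 9, the solution is not global. ∎
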